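# An asymptotic formula for sums of two squareful numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V(x)$ count the integers up to $x$ that are sums of two squareful numbers. We prove that
$$V(x)\sim C\,x(\log\log x)^{2^{2/3}-1}(\log x)^{2^{-1/3}-1}$$
for a constant $C>0$. This solves a problem of Erdős and proves, in a stronger form, a conjecture of Blomer and Granville. We also find the limiting distribution of the number of representations. In particular, asymptotically two thirds of these integers have exactly one representation.

## 1. Introduction

A positive integer is *squareful* if every prime dividing it does so at least twice. Let $R(n)$ be the number of unordered representations of $n$ as a sum of two squareful numbers, and let $V(x)=\#\{n\le x:R(n)\ge1\}$. Put
$$\kappa=2^{-1/3},\qquad z=2^{2/3},\qquad M(x)=\frac{x(\log\log x)^{z-1}}{(\log x)^{1-\kappa}}.$$

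### Previous results

Erdős [Er] asked for the asymptotic behaviour of $V(x)$ and suggested $cx/\sqrt{\log x}$. Odoni [Od] disproved this guess, and Baker and Brüdern [BB] gave a nontrivial upper bound. Blomer [Bl] proved that $V(x)=x(\log x)^{\kappa-1+o(1)}$. The best result known to us is due to Blomer and Granville [BG]: for some real $A$,
$$\frac{x(\log\log x)^{A}}{(\log x)^{1-\kappa}}\ll V(x)\ll M(x).$$
They conjectured that $V(x)\asymp M(x)$.

### New results

**Theorem 1.** *We have $V(x)\sim C\,M(x)$, where $C>0$ is the constant in (16).*

**Theorem 2.** *For each $r\ge1$,*
$$\lim_{x\to\infty}\frac{\#\{n\le x:R(n)=r\}}{V(x)}=p_r,\qquad\text{where}\quad\sum_{r\ge1}p_ru^r=1-(1-u)^{2/3}.$$
*Thus $p_1=2/3$, $p_2=1/9$ and $p_3=4/81$.*

Both results are unconditional. The proofs use Siegel's theorem and give no effective rate of convergence.

For $0<\theta\le1$ put $\phi(r)=1-(1-\theta)^r$, with $\phi(0)=0$. We shall prove that
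$$\sum_{n\le x}\phi(R(n))\sim\theta^{2/3}\,C\,M(x).\tag{1}$$
The case $\theta=1$ is Theorem 1. Taking $u=1-\theta$ in (1) shows that the generating functions $V(x)^{-1}\sum_{n\le x,\,R(n)\ge1}u^{R(n)}$ tend to $1-(1-u)^{2/3}$ on $[0,1)$. They are bounded on the unit disc, so Theorem 2 follows from Vitali's theorem.

### Method and credits

Browning and Van Valckenborgh [BV] study squareful solutions of $A+B=C$ by writing each term as a square times a cube. This splits the problem into a family of conics with local conditions, whose contributions are then summed. We apply this idea to $A+B=n$.

Here the dominant conics have a parameter $d$ of size about $(\log x)^{0.367}$. On each of them, a representation of $n$ is a relation among the prime factors of $n$ in a finite group $H_d$ (§3). The number of relations obeys a Poisson law (§4), whose parameter depends on $L(1,\chi_d)$ and on a Selmer group. We find the joint distribution of these data in §5 and sum over the conics in §6.

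The comparison of $2^{\omega(n)}$ with a class number comes from [Bl, BG]. The Poisson law is a variant of one of Erdős and Hall [EH]. The treatment of Selmer groups adapts the moment method of Heath-Brown [HB] and Fouvry and Klüners [FK1, FK2].

### Notation

The letter $d$ denotes a positive squarefree integer, and $\chi_d$ is the quadratic character attached to $K=\mathbb Q(\sqrt{-d})$. We put
$$\|d\|=d\,z^{-\omega(d)},\qquad \mathcal L_d=\prod_{p>2}\Big(1-\frac{\chi_d(p)}p\Big)^{-1},\qquad \Lambda_d=\Big|\sum_p\frac{\chi_d(p)}p\Big|+\sum_{p\mid d}\frac1p.$$
The Hilbert symbol is $(\cdot,\cdot)_p$. Let $\mathcal M$ be the set of positive integers whose odd part is squareful. The sum $\sum_{m\in\mathcal M}m^{-s}$ converges for $s>1/2$.

## 2. Standard tools

**(T1)** [Te, Chapter III.3]. If $g$ is multiplicative and $0\le g(p^a)\le A$, then
$$\sum_{n\le X}g(n)\ll_A\frac X{\log X}\exp\Big(\sum_{p\le X}\frac{g(p)}p\Big).$$

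**(T2)** (Sathe–Selberg.) Let $0\le\rho(p)\le2$, with $\rho(p)=1$ for $p>y\ge3$. Put
$$f(n)=\mu^2(n)\prod_{p\mid n}\rho(p),\qquad G(s)=\frac1{\Gamma(s+1)}\prod_p\Big(1+\frac{s\rho(p)}p\Big)\Big(1-\frac1p\Big)^s.\tag{2}$$
There is an absolute constant $A_0$ such that, for $\ell=\log\log X$ and $1\le k\le5\ell$,
$$\sum_{\substack{n\le X\\\omega(n)=k}}f(n)=\frac X{\log X}\frac{\ell^{k-1}}{(k-1)!}\left\{G\Big(\frac{k-1}\ell\Big)+O\Big(\frac{\max_{|s|\le6}|G(s)|}\ell+\frac{\ell(\log y)^{A_0}}{\log X}\Big)\right\}.$$

To see the uniformity in $y$, write $s^{\omega}f=\tau_s*g$ for $|s|\le5$. Then $g(p)=s(\rho(p)-1)$ vanishes for $p>y$, so $\sum|g(n)|(\log3n)^{11}/n\ll(\log y)^{A_0}$. The error in [MV, Theorem 7.18] is linear in this quantity. The coefficient of $s^k$ is then extracted as in [MV, Theorem 7.19].

**(T3)** Let $A$ be fixed and $|s|\le2$. If $\chi$ is nonprincipal of modulus at most $(\log X)^A$ and $\omega(b)\le(\log X)^A$, then
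$$\sum_{n\le X,\ (n,b)=1}\mu^2(n)s^{\omega(n)}\chi(n)\ll_AX(\log X)^{-A}.$$
This follows by discarding the $\exp(\sqrt{\log X})$-smooth integers and applying the Siegel–Walfisz theorem to the largest prime factor of $n$.

**(T4)** [HB, Part I, Lemma 4]. If $|a_m|,|b_n|\le1$ are supported on odd squarefree $m\in(M,2M]$ and $n\in(N,2N]$, then uniformly in $X$,
$$\sum_{mn\le X}a_mb_n\Big(\frac nm\Big)\ll MN\min(M,N)^{-1/32}.$$

## 3. The conics

Let $R_d(n)$ count the unordered representations $n=A+B$ by squareful numbers in which $AB/d$ is a square. Then $R(n)=\sum_dR_d(n)$.

Let $T$ be the conic $a^2+db^2=1$, regarded as the group of elements $t=a+b\sqrt{-d}$ of norm one. Put $\alpha(t)=(1+a)/2$, so that $\alpha(1-\alpha)=db^2/4$. Write $T_p=T(\mathbb Q_p)$, and let $T_p^0$ be the subgroup of elements that are units at all primes above $p$. For $e\ge0$ define
$$\Omega_p(e)=\big\{t\in T_p:\ e+v_p(\alpha)\text{ and }e+v_p(1-\alpha)\text{ lie in }\{0,2,3,\dots,\infty\}\big\},$$
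and put $T_p^1=\Omega_p(0)$.

**Lemma 3.**

1. *$T_p^1$ is a subgroup of $T_p^0$. Its index is $1$ if $p\nmid2d$, and $p-\chi_d(p)$ if $p\mid2d$.*
2. *$\Omega_p(e)$ is a union of cosets of $T_p^1$ and is stable under inversion. Its elements satisfy $|v_{\mathfrak p}(t)|\le e$ for $\mathfrak p\mid p$.*
3. *For odd $p$, the set $\Omega_p(1)$ is empty unless $p$ splits in $K$. In that case it consists of the two cosets $v_{\mathfrak p}(t)=\pm1$.*

*Proof.* We have $t\in\Omega_p(0)$ exactly when $\alpha\in\mathbb Z_p$ and $v_p(db^2/4)\ne1$. This is equivalent to $b\in d^*\mathbb Z_p$, where $d^*=\operatorname{lcm}(4,d)$; at $p=2$, use that $\alpha(1-\alpha)$ is even. So $T_p^1$ is the norm one group of the order $\mathbb Z_p[d^*\sqrt{-d}]$.

For odd $p\mid d$, the map $t\mapsto b/a\bmod p$ identifies $T^0_p/T^1_p$ with $\mathbb F_p$. For $p=2$, consider $a^2+db^2=1$ modulo $8$. If $d\equiv1\pmod4$, there is one nontrivial coset, given by $b$ odd. If $d$ is even, there is one, given by $b\equiv2\pmod4$. If $d\equiv3\pmod4$, then $a,b\in\mathbb Z_2$ forces $4\mid b$, so $T^0_2/T^1_2\cong(\mathcal O_K/2)^\times$. This proves part 1.

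Put $i(t)=\max(0,-v_p(\alpha))$. For $e\ge1$,
$$\Omega_p(e)=\{t:e-i(t)\in\{0,2,3,\dots\}\}.$$
If $\alpha\in p^{-i}\mathbb Z_p$ with $i\ge0$, then $a$ and $db$ lie in $p^{-i}\mathbb Z_p$, since $(db)^2=d(1-a^2)$. For $t_0=a_0+b_0\sqrt{-d}\in T_p^1$ we therefore have
$$\alpha(tt_0)-\alpha(t)=a\,\frac{a_0-1}2-db\,\frac{b_0}2\in p^{-i}\mathbb Z_p.$$
Hence $i(t)$ is invariant under $T_p^1$. Inversion preserves $\alpha$.

If $p$ does not split, then $T_p=T_p^0$, and $i(t)=0$ when $p$ is odd. If $p$ splits, identify $t$ with its $\mathfrak p$-component $\tau\in\mathbb Q_p^\times$. Then $\alpha=(1+\tau)^2/4\tau$, so $|v_p(\tau)|\le i(t)$, with equality for odd $p$. Parts 2 and 3 follow. ∎

Define
$$\Sigma_d(n)=\prod_{p\mid n}\Omega_p(v_p(n))/T_p^1\ \subset\ \bigoplus_pT_p/T_p^1,\qquad H_d=\Big(\bigoplus_pT_p/T_p^1\Big)\Big/T(\mathbb Q).$$
We write $H_d$ additively and put $h_d=|H_d|$. Lemma 3 gives, uniformly in $d$,
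$$|\Sigma_d(m)|\le3\prod_{p\mid m}(2v_p(m)+1)\prod_{p\mid m,\ p>2}p\ll m^{0.51}\qquad(m\in\mathcal M).\tag{3}$$

**Lemma 4.** *If some odd prime divides $n$ exactly once, then $2R_d(n)$ is the number of elements of $\Sigma_d(n)$ with image $0$ in $H_d$.*

*Proof.* A point $t\in T(\mathbb Q)$ lies in every $\Omega_p(v_p(n))$ exactly when $A=n\alpha$ and $B=n(1-\alpha)$ are each squareful or zero. The hypothesis excludes $AB=0$ and $A=B$. Each representation counted by $R_d(n)$ thus comes from exactly four points $\pm t,\pm\bar t$. The kernel of $T(\mathbb Q)\to\bigoplus T_p/T_p^1$ is $\{\pm1\}$. ∎

By Hilbert's Theorem 90, each $t\in T_p$ has the form $\gamma/\bar\gamma$. Let $\partial_p(t)$ be the class of the norm $N\gamma$ in $\mathbb Q_p^\times/\mathbb Q_p^{\times2}$. Taking $\gamma=1+t$ gives $\partial_p(t)=\alpha(t)$ for $t\ne-1$, and $\partial_p(-1)=d$. Define
$$\operatorname{Sel}_d=\{e\ge1:\ e\mid d,\ (e,d)_p=1\text{ for all }p\}.$$
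This is a group under multiplication modulo squares.

**Lemma 5.** *We have*
$$h_d=\frac4\pi\mathcal L_d\|d\|^{3/2}.\tag{4}$$
*The map $e\mapsto\psi_e$, where $\psi_e((t_p))=\prod_p(e,\partial_pt_p)_p$, is an isomorphism from $\operatorname{Sel}_d$ to the dual of $H_d/2H_d$.*

*Proof.* Let $\Delta$, $\mu_K$ and $\mathrm{Cl}$ be the discriminant, roots of unity and class group of $K$. The fractional ideals of norm one are the ideals $\mathfrak a/\bar{\mathfrak a}$, and their classes form $\mathrm{Cl}^2$. So there is an exact sequence
$$1\to\mu_K/\{\pm1\}\to\prod_pT_p^0/T_p^1\to H_d\to\mathrm{Cl}^2\to1.$$
Genus theory, the class number formula and Lemma 3 give
$$h_d=\frac2\pi\,(2-\chi_d(2))L(1,\chi_d)\,\frac{d_{\rm odd}\sqrt{|\Delta|}}{2^{\omega(\Delta)}}.$$
The last fraction equals $d^{3/2}2^{-\omega(d)}=\|d\|^{3/2}$, which proves (4).

The map $\gamma\mapsto(\gamma_p/\bar\gamma_p)_p$ is a surjection from the idele class group of $K$ onto $H_d$. It is trivial on the ideles of $\mathbb Q$. A quadratic character of $H_d$ pulls back to a Galois invariant Hecke character. By class field theory this has the form $\xi\circ N$, where the Hecke character $\xi$ of $\mathbb Q$ is unique up to $\chi_d$. Triviality on the ideles of $\mathbb Q$ gives $\xi^2=1$. So the character is $\psi_e$ for a unique squarefree $e>0$.

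Conversely, every $\psi_e$ is trivial on $T(\mathbb Q)$ by Hilbert reciprocity. It defines a character of $H_d$ exactly when $e$ is orthogonal to every $\partial_p(T_p^1)$. These groups are as follows.

- For $p\nmid2d$, it is the group of unit classes.
- For odd $p\mid d$, it is $\langle d\rangle$, since one of $\pm t$ has $\alpha\equiv1\pmod p$.
- For $p=2$, one of $\pm t$ has $\alpha$ odd, and then $1-\alpha=db^2/4\alpha$ with $4\mid b$. So it is $\langle d\rangle$ for even $d$ and $\langle5,d\rangle$ for odd $d$.

Orthogonality to all of them says exactly that $e\in\operatorname{Sel}_d$. ∎

For $m\in\mathcal M$ and $c\in H_d/2H_d$, let $Z_{d,m}(c)$ be $|\operatorname{Sel}_d|$ times the number of elements of $\Sigma_d(m)$ with image $c$. Its mean over $c$ is $|\Sigma_d(m)|$. By orthogonality,
$$Z_{d,m}(c)=\sum_{e\in\operatorname{Sel}_d}\psi_e(c)\prod_{p\mid m}\ \sum_{t\in\Omega_p(v_p(m))/T^1_p}(e,\partial_pt)_p.\tag{5}$$

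For a split prime $\mathfrak p\nmid2$, let $[\mathfrak p]\in H_d$ be the image of the coset $v_{\mathfrak p}(t)=1$. Then $[\bar{\mathfrak p}]=-[\mathfrak p]$.

**Lemma 6.** *For fixed $A$, uniformly for $d\le(\log X)^A$ and $g\in H_d$,*
$$\#\{\mathfrak p\nmid2\text{ split}:N\mathfrak p\le X,\ [\mathfrak p]=g\}=\frac{\pi(X)}{h_d}+O_A\Big(\frac X{(\log X)^A}\Big).$$

*Proof.* The characters of $H_d$ pull back to ray class characters of $K$ modulo $8d$. Apply the uniform prime number theorem for Hecke characters [IK, §5.10] and orthogonality. Only real characters can have exceptional zeros. By the proof of Lemma 5, their $L$-functions are products of two Dirichlet $L$-functions of conductor $O(d)$, so Siegel's theorem applies. ∎

## 4. A Poisson law

We write $\mathbb E_c$ for the average over $c\in H/2H$.

**Lemma 7.** *Fix $B\ge1$. Let $H$ be a finite abelian group with $|H/2H|\le B$, and let $S\subset H$ satisfy $2^j|S|\le B|H|$. Choose $g_1,\dots,g_j\in H$ independently and uniformly, and put*
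$$N=\#\Big\{\epsilon\in\{\pm1\}^j:\epsilon_1=1,\ \sum\epsilon_ig_i\in S\Big\}.$$
*Then as $j\to\infty$, uniformly in $H$ and $S$,*
$$\mathbb E\,\phi(N)=\mathbb E_c\big(1-e^{-\theta\lambda_c}\big)+o(1),\qquad\lambda_c=\frac{2^{j-1}|S\cap c|}{|2H|}.$$

*Proof.* Condition on $\sum g_i$ lying in $c=c_0+2H$, and put $G=2H$. Then $g_1'=\sum g_i-c_0$ and $g'_i=-2g_i$ (for $i\ge2$) are independent and uniform in $G$. The variable $N$ counts the $v\in\{0,1\}^j$ with $v_1=1$ and $v\cdot g'\in S'$, where $S'=(S\cap c)-c_0$. Put $\sigma=|S'|/|G|$, so that $\lambda_c=2^{j-1}\sigma\le B^2$. By the Bonferroni inequalities, it suffices to show that for fixed $r$ the $r$th factorial moment of $N$ is $\lambda_c^r+o(1)$.

This moment is a sum over $r\times j$ zero–one matrices with distinct rows and first column $(1,\dots,1)$. Each matrix contributes the probability that $v\cdot g'\in S'$ for all its rows $v$. Let $\mathcal C\subset\{0,1\}^r$ be its set of columns. There are $(1+o(1))2^{r(j-1)}$ matrices with $\mathcal C=\{0,1\}^r$, and each contributes $\sigma^r$. They give the main term.

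Now fix $\mathcal C\ne\{0,1\}^r$. Choose a maximal set $I$ of rows that is linearly independent modulo every odd prime, and put $s=|I|\ge1$. The projection of $\mathcal C$ to $\mathbb Z^I$ spans a lattice of index $2^a$, with $a=O_r(1)$. So $(v\cdot g')_{v\in I}$ is uniform on a subgroup of $G^I$ of index at most $|G/2^aG|^s\le B^{as}$. Each matrix with column set $\mathcal C$ therefore contributes $O(\sigma^s)$.

We claim that $|\mathcal C|\le2^s-1$. This is clear if $s=r$. Otherwise each row outside $I$ is, modulo some odd prime, a linear combination of the rows in $I$. A column is then determined by its projection to $\{0,1\}^I$. If all $2^s$ projections occurred, such a linear form would take only the values $0$ and $1$ on the whole cube. Modulo an odd prime, it would have to be zero or a single coordinate. This is impossible because the rows are nonzero and distinct.

The matrices with column set $\mathcal C$ thus contribute $O((2^s-1)^j\sigma^s)=O((1-2^{-r})^j)$ in total. ∎

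## 5. Averaging over the conics

In view of (4), we order $d$ by $\|d\|$. Put $\mathcal D(U)=\{d:\|d\|\le U\}$ and
$$c_0=\frac1{\Gamma(z)}\prod_p\Big(1+\frac zp\Big)\Big(1-\frac1p\Big)^z.$$

**Lemma 8.**

1. *For fixed $q$, the number of $d\in\mathcal D(U)$ coprime to $q$ is asymptotic to*
$$c_0\prod_{p\mid q}(1+z/p)^{-1}\,U(\log U)^{z-1}.$$
2. *Fix $B\ge1$ and a real number $a$. Suppose that $F(d)\ll B^{\omega(d)}$, and that $\sum_{d\le D}s^{\omega(d)}F(d)\ll D(\log D)^a$ for $|s|=z$ and $U\le D\le U^2$. Then*
$$\sum_{d\in\mathcal D(U)}F(d)\ll U(\log U)^a\log\log U.$$

*Proof.* Rankin's trick with exponent $1+1/\log U$ gives
$$\sum_{d\in\mathcal D(U)}B^{\omega(d)}\ll_BU(\log U)^{Bz}.\tag{6}$$
When $\omega(d)=j$, the condition $\|d\|\le U$ reads $d\le Uz^j$. Put $\ell=\log\log U$.

For part 1, the terms with $j>4\ell$ are negligible by (6) with $B=2$, because $2z-4\log2<z-1$. Apply (T2) with $\rho(p)=1_{p\nmid q}$ to the other terms. Their sum is
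$$\frac U{\log U}\sum_{1\le j\le4\ell}\frac{z^j\ell^{j-1}}{(j-1)!}\Big(G\Big(\frac{j-1}\ell\Big)+o(1)\Big)\sim zG(z)U(\log U)^{z-1}.$$

For part 2, the terms with $j>J\ell$ are negligible by (6) if the constant $J$ is large. By Cauchy's formula, each remaining $j$ contributes $O(z^{-j}\cdot Uz^j(\log U)^a)$. ∎

### Euler products

**Lemma 9.** *Let $\delta=1/160$ and $2\le w\le U$. For all but a proportion $O(w^{-\delta})$ of $d\in\mathcal D(U)$,*
$$\Big|\sum_{p>w}\frac{\chi_d(p)}p\Big|+\sum_{p\mid d,\ p>w}\frac1p\ll w^{-\delta}.$$
*Moreover, for each fixed $B$, the mean of $e^{B\Lambda_d}$ over $\mathcal D(U)$ is $O_B(1)$.*

*Proof.* We may assume that $U$ is large. Since $|\mathcal D(zU/p)|\ll|\mathcal D(U)|/p$, the second sum has mean $O(1/w)$, which is sufficient.

For the first sum, suppose first that $w\ge w_*=(\log U)^{3/\delta}$, and put $D=Uw^{2\delta}$. If $d\in\mathcal D(U)$ exceeds $D$, then $z^{\omega(d)}>w^{2\delta}$. By (6), there are $O(Uw^{-\delta})$ such $d$. For $d\le D$, the primes $p>\exp(U^\delta)$ contribute $O(1/U)$ by Siegel–Walfisz. Dyadic decomposition and (T4) give
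$$\sum_{d\le D}\Big|\sum_{w<p\le\exp(U^\delta)}\frac{\chi_d(p)}p\Big|\ll D\big(w^{-5\delta}+U^\delta D^{-5\delta}\big)\ll Uw^{-2\delta}.$$
Markov's inequality completes this case.

If $w<w_*$, use the case just proved for the primes $p>w_*$. The sum over $w<p\le w_*$ has mean square $O(1/w)$. Indeed, by (T3) and Lemma 8, each off-diagonal mean of $\chi_d(p)\chi_d(p')$ is $O((\log U)^{-A})$ for every $A$. Chebyshev's inequality now gives the first assertion.

It follows that $e^{\Lambda_d}\ll(\log w)^2$ outside a proportion $O(w^{-\delta})$, for every $2\le w\le U$. By Siegel's theorem, $e^{\Lambda_d}\le U^{o(1)}$ on all of $\mathcal D(U)$. These two bounds give the second assertion. ∎

### Selmer groups

Fix a finite set $P$ of primes containing $2$. Write $[a]$ for the class of $a$ in $\mathcal Q=\prod_{p\in P}\mathbb Q_p^\times/\mathbb Q_p^{\times2}$. Let $W_d$ be the image of $\operatorname{Sel}_d\to\mathcal Q$, and let $\beta_d$ be the size of the kernel. Call $([d],W_d,\beta_d)$ the *$P$-type* of $d$. It is determined by the $P'$-type for any $P'\supset P$.

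**Proposition 10.** *As $U\to\infty$, the distribution of the $P$-type on $\mathcal D(U)$ converges to a probability distribution.*

*Proof.* Fix $w_0\in\mathcal Q$ and put $q=4\prod_{p\in P}p$. If $[d]=w_0$, then $d=d_0d'$, where $(d',q)=1$ and $d_0\mid q$ is determined by $w_0$. Also $W_d$ lies in
$$\mathcal Q(w_0)=\{w:(w,w_0)_p=1\text{ for }p\in P,\ \ v_p(w)\text{ even for }p\in P,\ p\nmid d_0\}.$$
Fix $r\ge1$ and $w_1,\dots,w_r\in\mathcal Q(w_0)$. We compute the mean of
$$F(d)=1_{[d]=w_0}\,\#\{(e_i)\in\operatorname{Sel}_d^{\,r}:[e_i]=w_i\}=1_{[d]=w_0}\,1_{w_1,\dots,w_r\in W_d}\,\beta_d^{\,r}.$$

*Step 1: expansion.* The class $w_i$ determines $b_i=\gcd(e_i,d_0)$. For $v\in\mathbb F_2^r$ write $b^v=\prod b_i^{v_i}$, and define $e^v$ and $w^v$ in the same way. The Selmer conditions at $p\in P$ hold automatically. At $p\mid d'$, their indicator is $2^{-r}\sum_v(e^v,d)_p$. Here
$$(e_i,d)_p=\Big(\frac{e_i}p\Big)\ \text{ if }p\nmid e_i,\qquad (e_i,d)_p=\Big(\frac{-d/e_i}p\Big)\ \text{ if }p\mid e_i.$$
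Give $p$ the label $\lambda=(u,v)\in\mathbb F_2^r\times\mathbb F_2^r$, where $u_i=1_{p\mid e_i}$. Let $D_\lambda$ be the product of the primes with label $\lambda$. Writing $\lambda'=(u',v')$, we obtain
$$F(d_0d')=2^{-r\omega(d')}\sum_{\prod D_\lambda=d'}I(\mathbf D)\prod_\lambda\Big(\frac{(-d_0)^{u\cdot v}b^v}{D_\lambda}\Big)\prod_{\lambda\ne\lambda'}\Big(\frac{D_{\lambda'}}{D_\lambda}\Big)^{v\cdot(u+u')}.\tag{7}$$
The factor $I$ is the indicator of the conditions $[d_0\prod D_\lambda]=w_0$ and $[b_i\prod D_\lambda^{u_i}]=w_i$.

Put $Q(u,v)=u\cdot v$. Call $\lambda$ and $\lambda'$ *linked* if $Q(\lambda+\lambda')=1$. By quadratic reciprocity, the summand in (7) is a product of one Jacobi symbol for each linked pair and a function $\Theta$ of the residues $D_\lambda\bmod q$, with $|\Theta|\le1$.

The differences of a pairwise unlinked set of labels span a subspace on which $Q$ vanishes. Such a set therefore has at most $2^r$ elements, with equality only for cosets of $r$-dimensional subspaces on which $Q$ vanishes. Call these cosets *maximal*. For a maximal $\mathcal U$, let $\Theta_{\mathcal U}$ be the mean of $\Theta$ over $(D_\lambda)_{\lambda\in\mathcal U}$ in $(\mathbb Z/q)^\times$, with the other variables equal to $1$. Put $c_F=\sum_{\mathcal U}\Theta_{\mathcal U}$.

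*Step 2: the character sum.* We claim that, uniformly for $|s|=z$,
$$\sum_{d'\le D,\ (d',q)=1}s^{\omega(d')}\big(F(d_0d')-c_F\big)\ll D(\log D)^{z-1-z2^{-r-1}},\tag{8}$$
where $d'$ is squarefree. Insert (7). Each prime then carries a weight of modulus $z2^{-r}<1$. Put
$$Y_1=(\log D)^{32(4^r+1)},\qquad Y_2=\exp\big((\log D)^{2^{-2r-1}}\big).$$
Divide the range of each variable into $\{1\}$, $(1,Y_1]$, $(Y_1,Y_2]$ and $(Y_2,\infty)$. Call a variable in the last range *large*. Each of the resulting $O_r(1)$ sums falls into one of four cases.

(a) *Fewer than $2^r$ variables are large.* Take absolute values and apply (T1), with $g(p)=2^rz$ for $p\le Y_2$ and $g(p)=(1-2^{-r})z$ for $p>Y_2$. This gives the bound in (8).

(b) *A large variable is linked to one exceeding $Y_1$.* Fix all the other variables, and fix the residues of these two modulo $q$. Their Jacobi symbol enforces their coprimality, so (T4) applies on dyadic ranges. The total is $\ll D(\log D)^{4^r}Y_1^{-1/32}=D/\log D$.

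(c) *Case (b) fails, but a large variable $D_\lambda$ is linked to one exceeding $1$.* The product $N$ of the variables linked to $D_\lambda$ is squarefree and coprime to $q$, and $1<N\le Y_1^{4^r}$. Expand the dependence on $D_\lambda\bmod q$ in characters. The sum over $D_\lambda$ then involves only nonprincipal characters modulo $qN$. By (T3), the total is $O(D/\log D)$.

(d) *None of the above.* The labels of the large variables then form a maximal coset $\mathcal U$. Every other label is linked to a member of $\mathcal U$, so all other variables equal $1$. Expand $\Theta$ in characters modulo $q$. By (T3), only the principal term matters. In that term, the conditions $D_\lambda>Y_2$ can be removed at the cost of the bound in (a). What remains is $\Theta_{\mathcal U}\sum_{d'}s^{\omega(d')}$.

This proves (8).

*Step 3: the constant.* Let $\mathcal U$ be a maximal coset of the subspace $\mathcal U_0$. Put $x_\lambda=(D_\lambda-1)/2\bmod2$. On $\mathcal U$, the last product in (7) equals $(-1)^{\Psi(x)}$, where
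$$\Psi(x)=\sum_{\{\lambda,\lambda'\}\subset\mathcal U}v\cdot(u+u')\,x_\lambda x_{\lambda'}.$$
Suppose that $\mathcal X\subset\mathcal U$ has even size and that $\sum_{\lambda\in\mathcal X}u=0$. Then $\Psi(x+1_{\mathcal X})=\Psi(x)+\Psi(1_{\mathcal X})$. Multiply each $D_\lambda$ with $\lambda\in\mathcal X$ by the same $g\in(\mathbb Z/q)^\times$, represented by a positive integer. This preserves $I$ and multiplies $\Theta$ by
$$(-1)^{\Psi(1_{\mathcal X})(g-1)/2}\prod_{\lambda\in\mathcal X}\Big(\frac{(-d_0)^{u\cdot v}b^v}g\Big).$$
If $\Theta_{\mathcal U}\ne0$, this factor must always equal $1$.

First take $g\equiv-1\pmod q$, and let $\mathcal X$ be an affine plane with directions $(u',v'),(u'',v'')\in\mathcal U_0$. Then $\sum_{\mathcal X}Q=0$, and summing over the six pairs gives $\Psi(1_{\mathcal X})=u'\cdot v''$. So $u'\cdot v''=0$ for all elements of $\mathcal U_0$. By dimension, $\mathcal U_0=A\times A^\perp$ for a subspace $A\subset\mathbb F_2^r$.

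Next take $\mathcal X=\{\lambda,\lambda+(0,v')\}$ with $0\ne v'\in A^\perp$. We find that $(-d_0)^{u\cdot v'}b^{v'}$ is a square. Hence $\mathcal U=A\times(v_0+A^\perp)$ for some $v_0$, and $e^{v'}$ is a square for every $v'\in A^\perp$. So $I$ vanishes identically unless
$$w^{v'}=1\quad\text{for all }v'\in A^\perp.\tag{9}$$

Conversely, suppose that (9) holds and that $\mathcal U=A\times(v_0+A^\perp)$. Hilbert reciprocity gives $\Theta=I\prod_{p\mid d'}(e^{v_0},d)_p=I$. The group $(\mathbb Z/q)^\times$ has $2^{|P|+1}$ square classes, so $I$ has mean $2^{-(|P|+1)(1+\dim A)}$. There are $2^{\dim A}$ such cosets for each $A$. Therefore
$$c_F=2^{-|P|-1}\sum_{A\text{ satisfying }(9)}2^{-|P|\dim A}\ll2^{r^2/4},\tag{10}$$
since $\mathbb F_2^r$ has $O(2^{r^2/4})$ subspaces.

*Step 4: the distribution.* By (8) and Lemma 8, the mean of $F$ over $\mathcal D(U)$ tends to
$$c_F\,\|d_0\|^{-1}\prod_{p\in P}(1+z/p)^{-1}.$$
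In particular, every moment of $\beta_d$ is bounded. So the distributions of the types are tight, and the moments pass to every subsequential limit.

Fix a subgroup $W\subset\mathcal Q(w_0)$. Let $a_j$ and $a_j'$ be the probabilities of the event $\{[d]=w_0,\ W_d\supset W,\ \beta_d=2^j\}$ under two subsequential limits. For $r>\dim W$, choose $w_1,\dots,w_r$ generating $W$. It follows that the entire function $E(\zeta)=\sum_j(a_j-a_j')\zeta^j$ vanishes at $2^r$ and is $O(2^{r^2/4})$ on $|\zeta|=2^r$.

If $E\not\equiv0$, Jensen's formula would force its maximum on that circle to be at least $2^{r^2/2-O(r)}$. Hence $E\equiv0$. Möbius inversion over $W$ shows that the two limits agree. ∎

*Remark.* The limit law is explicit. The local classes of $d$ are independent, with $p\mid d$ having probability $z/(p+z)$ and the unit part being uniform. Put $\iota=0$ if $d\equiv3\pmod4$, and $\iota=1$ otherwise, so that $|\mathcal Q(w_0)|=2^{|P|+\iota}$. Given $[d]=w_0$, the group $\operatorname{Sel}_d$ is distributed as the kernel of a uniformly random linear map $\mathbb F_2^{N+\iota}\to\mathbb F_2^N$, as $N\to\infty$, with a uniformly random homomorphism to $\mathcal Q(w_0)$. Indeed, the moments of this model tend to the sum over $A$ in (10), and Step 4 applies.

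### The sum over $d$

For $m\in\mathcal M$, put $\rho_{d,m}(p)=2$ if $p\nmid2m$ and $\chi_d(p)=1$, and put $\rho_{d,m}(p)=0$ otherwise. Let $G_{d,m}$ be the corresponding function (2). Since $\rho_{d,m}(p)-1=\chi_d(p)-1_{p\mid d}$ for $p\nmid2m$, we have
$$G_{d,m}(s)\ll m^{0.01}e^{6\Lambda_d}\qquad(|s|\le6).\tag{11}$$
Define
$$\Phi_{d,m}(U)=\mathbb E_c\Big(1-\exp\Big(-\frac{\theta\,U^{3/2}Z_{d,m}(c)}{2h_d}\Big)\Big),\qquad\mathcal E(d,U)=e^{7\Lambda_d}\min\Big(1,\frac{U}{\|d\|}\Big)^{3/2}.$$
By (3), (4) and (11),
$$G_{d,m}(\kappa)\Phi_{d,m}(U)\ll m^{0.01}\mathcal E(d,m^{0.35}U).\tag{12}$$

Let $\mathcal G_B(U)$ be the set of $d$ with $U/B<\|d\|\le BU$, $\Lambda_d\le B$ and $|\operatorname{Sel}_d|\le B$. Then
$$\sum_d\mathcal E(d,U)\ll|\mathcal D(U)|,\qquad\lim_{B\to\infty}\limsup_{U\to\infty}\frac1{|\mathcal D(U)|}\sum_{d\notin\mathcal G_B(U)}\mathcal E(d,U)=0.\tag{13}$$
To see this, sum dyadically using Lemmas 8 and 9. This gives the first bound, and shows that the $d$ with $\|d\|/U\notin(1/B',B']$ contribute $O(|\mathcal D(U)|B'^{-1/3})$. In the remaining range, use Cauchy–Schwarz, Lemma 9, and the tightness of $\Lambda_d$ and $|\operatorname{Sel}_d|$.

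**Proposition 11.** *For each $m\in\mathcal M$ the limit*
$$c_m=\lim_{U\to\infty}\frac1{|\mathcal D(U)|}\sum_{d\in\mathcal D(U)}G_{d,m}(\kappa)\,\mathcal L_d^{-2/3}\,\mathbb E_c\big(Z_{d,m}(c)^{2/3}\big)$$
*exists. We have $c_1>0$ and $0\le c_m\ll m^{0.4}$. Moreover,*
$$\lim_{U\to\infty}\frac1{|\mathcal D(U)|}\sum_dG_{d,m}(\kappa)\Phi_{d,m}(U)=\Gamma(1/3)\Big(\frac{\pi\theta}8\Big)^{2/3}c_m.$$

*Proof.* Let $P$ be the set of primes dividing $2m$. The product in (5) depends only on $[d]$ and $[e]$. So the $P$-type determines the distribution of $Z_{d,m}(c)$ for uniform $c$. Consider the triple
$$\Xi_d=\big(P\text{-type of }d,\ \log\mathcal L_d,\ \log G_{d,m}(\kappa)\big).$$
Truncate both Euler products at $w>2m$. The resulting triple is a function of the $\{p\le w\}$-type, so it converges in law by Proposition 10. By Lemma 9, truncation changes $\Xi_d$ by $O(w^{-\delta})$ outside a proportion $O(w^{-\delta})$. Letting $w\to\infty$ shows that $\Xi_d$ converges in law to a probability measure $\nu$.

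Lemma 9, (3) and (11) give uniform integrability. So $c_m$ exists, equals the corresponding $\nu$-integral, and is $O(m^{0.4})$. For $m=1$ the integrand is everywhere positive, since $\mathbb E_c(Z_{d,1}(c)^{2/3})=|\operatorname{Sel}_d|^{-1/3}$.

We have $|\mathcal D(tU)|/|\mathcal D(U)|\to t$ for each $t>0$. Hence the counting measure of the pairs $(\|d\|/U,\Xi_d)$, divided by $|\mathcal D(U)|$, converges to $dt\otimes\nu$ on bounded ranges of $t$. The tails are controlled by (12) and (13). The last assertion now follows from (4) and the identity
$$\int_0^\infty\big(1-e^{-\lambda t^{-3/2}}\big)\,dt=\Gamma(1/3)\lambda^{2/3}.\qquad∎$$

## 6. Proof of (1)

Fix $\eta>0$ with $\eta\le1/200$ and $A_0\eta\le1/2$. Put
$$L=\log\log x,\qquad y=\exp((\log x)^\eta),\qquad y_1=\exp((\log x)^{2\eta}),$$
$$U_k=z^k,\qquad a_k=\frac x{\log x}\,\frac{L^{k-1}}{(k-1)!}\,2^{-k}.$$
Note that $U_k^{3/2}=2^k$ and $2^{-k}U_k=\kappa^k$. By Lemma 8 and the concentration of the Poisson distribution,
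$$\sum_{k\ge1}a_k|\mathcal D(U_k)|\sim c_0\kappa^z(\log z)^{z-1}M(x),\tag{14}$$
and the terms with $|k-\kappa L|>L^{2/3}$ contribute $o(M(x))$.

### Step 1: removing atypical integers

Write $n=mn'$, where $n'$ is the product of the odd primes dividing $n$ exactly once. Then $m\in\mathcal M$. Write $n'=n_1n_2$, where $n_1$ contains the primes up to $y$ and $n_2$ the rest. Put $k=\omega(n')$ and $j=\omega(n_2)$. Call $n$ *regular* if
$$m\le\log x,\qquad n_1\le y_1,\qquad j\ge L/10,\qquad k\le2L.$$

There are $O(x(\log x)^{-1/3})$ irregular $n\le x$. Indeed, by Rankin's trick and (T1), the four conditions successively remove at most a constant times
$$x(\log x)^{-2/5},\quad x\,y_1^{-1/\log y}(\log y)^{3},\quad x\,10^{L/10}(\log x)^{-0.9(1-\eta)},\quad x\,4^{-L}\log x$$
integers.

A representation $n=a^3u^2+b^3v^2$ counted by $R_d(n)$ has $d\mid ab$. So the number of $n\le x$ having a representation with $d>\log x$ is at most
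$$x\sum_{ab>\log x}(ab)^{-3/2}\ll x(\log x)^{-1/3}.$$
Since $1-\kappa<1/3$, both exceptional sets have size $o(M(x))$.

For $d\le\log x$, let $N(d,m,k)$ be the sum of $\phi(R_d(n))$ over the regular $n\le x$ with the given $m$ and $k$.

### Step 2: replacing the large primes by random classes

Fix $d,m,n_1,j$. By Lemmas 3 and 4, $R_d(n)=0$ unless every prime of $n'$ splits. If they all split and $n_2=N\mathfrak p_1\cdots N\mathfrak p_j$, then
$$R_d(n)=\#\Big\{(\sigma,\epsilon)\in\Sigma_d(mn_1)\times\{\pm1\}^j:\ \epsilon_1=1,\ \sum\epsilon_i[\mathfrak p_i]=\sigma\text{ in }H_d\Big\}.$$
Let $\Pi(n_1,j)$ be the expectation of $\phi$ of this count when the $[\mathfrak p_i]$ are replaced by independent uniform elements of $H_d$. By the union bound,
$$\Pi(n_1,j)\le\min\big(1,2^k|\Sigma_d(m)|/h_d\big).$$

Divide $(y,\infty)$ into intervals of the form $(t,t(1+1/\log x)]$, and consider a product of $j$ such intervals. By Lemma 6, the number of tuples $(\mathfrak p_i)$ with distinct norms in this box and with prescribed classes is $(1+o(1))h_d^{-j}$ times the number of tuples of distinct rational primes in the box. This is uniform, since each of the $j\le2L$ coordinates has relative error $O(1/\log x)$. Distinctness excludes only $O(L)$ choices in each coordinate.

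The product of the coordinates varies by a factor of at most $(1+1/\log x)^{2L}$ on each box. Each $n_2$ composed of split primes comes from $2^jj!$ tuples of prime ideals. Putting $x_\pm=x(1+1/\log x)^{\pm2L}\sim x$, we obtain
$$(1-o(1))N^*(x_-)\le N(d,m,k)\le(1+o(1))N^*(x_+),$$
where
$$N^*(X)=2^{-k}\sum_{\substack{n'\le X/m,\ \omega(n')=k\\ mn'\text{ regular}}}f(n')\,\Pi(n_1,j).$$
Here $f$ is defined by (2), with $\rho(p)=\rho_{d,m}(p)$ for $p\le y$ and $\rho(p)=1$ for $p>y$.

By Siegel–Walfisz, the function $G$ attached to this $\rho$ is $(1+o(1))G_{d,m}$, uniformly for $|s|\le6$. So (T2), (3), (4) and (11) give
$$N(d,m,k)\ll a_k\,m^{-0.99}\,\mathcal E(d,m^{0.35}U_k).\tag{15}$$
By (12), the same bound holds for the model term
$$\widetilde N(d,m,k)=a_k\,m^{-1}G_{d,m}(\kappa)\Phi_{d,m}(U_k).$$

### Step 3: the principal range

Fix a large $B$. Call $(d,m,k)$ *principal* if
$$m\le B,\qquad|k-\kappa L|\le L^{2/3},\qquad d\in\mathcal G_B(U_k).$$
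For such triples $d=(\log x)^{\kappa\log z+o(1)}$, where $\kappa\log z=0.366\ldots$.

By (13), the sum over $d$ of the right side of (15) is $O(a_k|\mathcal D(U_k)|m^{-0.6})$. This is summable over $m\in\mathcal M$. Now apply (14) and, for each fixed $m$, the second part of (13). It follows that the non-principal triples contribute at most $(\varepsilon(B)+o(1))M(x)$ to each of $\sum N$ and $\sum\widetilde N$, where $\varepsilon(B)\to0$ as $B\to\infty$.

In Steps 4 and 5, all triples are principal and implied constants may depend on $B$. We use the following consequence of (T1) and Stirling's formula.

**(R)** Let $g\ge0$ be multiplicative and supported on squarefree integers. Suppose that $g(p)\le A$ and $\sum_{y<p\le2x}g(p)/p\le L+O(1)$. Then for $\sqrt x\le X\le2x$,
$$\kappa^{-k}\sum_{n\le X}\kappa^{\omega(n)}g(n)\ll\kappa^{-k}X(\log x)^{\kappa-1+A\eta}=\frac Xx\,2^ka_k(\log x)^{A\eta+o(1)}.$$
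In particular, this bounds the sum of $g(n)$ over $n\le X$ with $\omega(n)=k$.

### Step 4: the count on one conic

We show that $N(d,m,k)=\widetilde N(d,m,k)+o(a_k)$, uniformly over principal triples. By (T2), for $X=x_\pm$,
$$2^{-k}\sum_{n'\le X/m,\ \omega(n')=k}f(n')=\frac{a_k}m\big(G_{d,m}(\kappa)+o(1)\big).$$
We discard two sets of $n'$, each contributing $o(a_k)$ to this sum.

*Irregular integers.* If $j<L/10$, then $\omega(n_1)>L/2$. Apply (R) to $f(n')2^{\omega(n_1)}$. These $n'$ contribute $\ll a_k2^{-L/2}(\log x)^{4\eta+o(1)}=o(a_k)$. For those with $n_1>y_1$, apply (R) to $f(n')n_1^{1/\log y}$ in the same way.

*Collisions.* Suppose that $n_1\le y_1$ and that $\Sigma_d(mn_1)\to H_d$ is not injective. Then two distinct elements differ by the image of some $t\in T(\mathbb Q)$ with $t\ne\pm1$. By Lemma 3,
$$(t)=(\mathfrak c/\bar{\mathfrak c})(\mathfrak a/\bar{\mathfrak a})^2$$
for integral ideals with $N\mathfrak c\mid m^2$ and $N\mathfrak a\mid n_1$. The ideal $\mathfrak c^2\mathfrak a^4$ is generated by $t\,N\mathfrak c\,(N\mathfrak a)^2$. This algebraic integer is not real, so its norm is at least $d/4$. Hence $N\mathfrak a\gg d^{1/4}$. Since $\mathfrak c^2\mathfrak a^4$ is principal, genus theory places $\mathfrak a$ in one of $O(4^{\omega(d)})=d^{o(1)}$ ideal classes, which depend only on $d$ and $m$.

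An ideal class contains $O(1+Y/\sqrt d)$ ideals of squarefree norm at most $Y$. Indeed, they correspond to primitive vectors of a planar lattice in a centred disc whose area is $O(Y/\sqrt d)$ times the covolume. So the set $\mathcal A$ of possible values of $N\mathfrak a$ satisfies
$$\sum_{b\in\mathcal A}\frac1b\ll d^{o(1)}\big(d^{-1/4}+d^{-1/2}\log y_1\big)\ll d^{-1/5}.$$
Its elements are squarefree and $y$-smooth. Cauchy–Schwarz therefore gives
$$\sum_{b\in\mathcal A}\frac{2^{\omega(b)}}b\ll d^{-1/10}(\log y)^2.$$
Write $n'=bn''$ with $b\in\mathcal A$, insert the factor $\kappa^{\omega(n')-k}=1$, and apply (R) to $n''$. The integers with a collision contribute
$$\ll a_k\,d^{-1/10}(\log x)^{4\eta+o(1)}=o(a_k).$$

For each remaining $n'$ with $f(n')\ne0$, let $S$ be the image of $\Sigma_d(mn_1)$ in $H_d$. The signs attached to the primes of $n_1$ have no effect modulo $2H_d$. So there is a class $c'$, depending on $n_1$, such that
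$$\frac{2^{j-1}|S\cap c|}{|2H_d|}=\frac{2^{k-1}Z_{d,m}(c+c')}{h_d}\qquad(c\in H_d/2H_d).$$
Both $|H_d/2H_d|$ and $2^j|S|/h_d$ are bounded in terms of $B$, and $j\ge L/10$. Lemma 7 gives $\Pi(n_1,j)=\Phi_{d,m}(U_k)+o(1)$, which proves the claim.

For each $k$ there are $O(|\mathcal D(U_k)|)$ principal triples. By (14), the errors $o(a_k)$ sum to $o(M(x))$.

### Step 5: different conics rarely represent the same integer

Let $(d,m,k)$ and $(d',m,k)$ be principal, with $d\ne d'$. If $R_d(n)R_{d'}(n)>0$, then every prime of $n'$ splits in both fields. Put $g(p)=4$ for such primes, and $g(p)=0$ otherwise.

For $p>y$ we have $g(p)=(1+\chi_d(p))(1+\chi_{d'}(p))$. The characters $\chi_d$, $\chi_{d'}$ and $\chi_d\chi_{d'}$ are nonprincipal, so $g$ satisfies the hypothesis of (R) by Siegel–Walfisz. Since $g(n')=4^k$, the number of such $n\le x$ is
$$\ll2^{-k}a_k(\log x)^{4\eta+o(1)}.$$
There are at most $U_k^2(\log x)^{o(1)}$ pairs $(d,d')$. The total for given $m$ and $k$ is therefore
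$$\ll a_kU_k\,\kappa^k(\log x)^{4\eta+o(1)}.$$
We have $\kappa^k=(\log x)^{\kappa\log\kappa+o(1)}$ and $\kappa\log\kappa<-0.18$. By (14), the number of triples $(n,d,d')$ of this kind is $o(M(x))$.

### Step 6: conclusion

The function $\phi$ is increasing and subadditive, with $0\le\phi\le1$. Steps 1, 3 and 5 therefore give
$$\Big|\sum_{n\le x}\phi(R(n))-\sum_{\text{principal}}N(d,m,k)\Big|\le(\varepsilon(B)+o(1))M(x).$$
By Step 4 we may replace $N$ by $\widetilde N$. By Step 3 we may then restore the non-principal triples. Letting $x\to\infty$ and then $B\to\infty$, we obtain
$$\sum_{n\le x}\phi(R(n))=\sum_{k\ge1}a_k\sum_{m\in\mathcal M}\frac1m\sum_dG_{d,m}(\kappa)\Phi_{d,m}(U_k)+o(M(x)).$$
Apply Proposition 11, with dominated convergence in $m$ justified by (12) and (13), and then apply (14). This proves (1) with
$$C=\Gamma(1/3)\Big(\frac\pi8\Big)^{2/3}\kappa^z(\log z)^{z-1}\,c_0\sum_{m\in\mathcal M}\frac{c_m}m.\tag{16}$$
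The series converges because $c_m\ll m^{0.4}$, and $C>0$ because $c_1>0$. Theorems 1 and 2 follow. ∎

## References

[BB] R. C. Baker and J. Brüdern, *On sums of two squarefull numbers*, Math. Proc. Cambridge Philos. Soc. 116 (1994), 1–5.

[Bl] V. Blomer, *Binary quadratic forms with large discriminants and sums of two squareful numbers*, J. reine angew. Math. 569 (2004), 213–234; Part II, J. London Math. Soc. (2) 71 (2005), 69–84.

[BG] V. Blomer and A. Granville, *Estimates for representation numbers of quadratic forms*, Duke Math. J. 135 (2006), 261–302.

[BV] T. D. Browning and K. Van Valckenborgh, *Sums of three squareful numbers*, Experiment. Math. 21 (2012), 204–211.

[Er] P. Erdős, *Problems and results on number theoretic properties of consecutive integers and related questions*, Proc. Fifth Manitoba Conference on Numerical Mathematics (1976), 25–44.

[EH] P. Erdős and R. R. Hall, *Some new results in probabilistic group theory*, Comment. Math. Helv. 53 (1978), 448–457.

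[FK1] É. Fouvry and J. Klüners, *On the 4-rank of class groups of quadratic number fields*, Invent. Math. 167 (2007), 455–513.

[FK2] É. Fouvry and J. Klüners, *Weighted distribution of the 4-rank of class groups and applications*, Int. Math. Res. Not. 2011, no. 16, 3618–3656.

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem*, Invent. Math. 111 (1993), 171–195; Part II, Invent. Math. 118 (1994), 331–370.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[MV] H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I: Classical Theory*, Cambridge Univ. Press, 2007.

[Od] R. W. K. Odoni, *A problem of Erdős on sums of two squarefull numbers*, Acta Arith. 39 (1981), 145–162.

[Te] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., Amer. Math. Soc., 2015.
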